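# Graphic Matroid Intersection and Bounded-Degree Minimum Spanning Trees in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that around each of its vertices, the spanning tree polytope is approximated within a factor $O(\log^2 n)$ by a flow network of near-linear size. This gives an exact deterministic $m^{1+o(1)}$-time algorithm for graphic matroid intersection, improving the $\tilde O(m\sqrt n)$ bound from the 1980s. We also show that iterated relaxation for spanning trees can be run with polylogarithmically many calls to an approximate LP solver. Together, these tools give an almost-linear-time algorithm for the bounded-degree minimum spanning tree problem, with cost at most $(1+\epsilon)\mathrm{OPT}$ and every degree bound exceeded by at most 2.

## 1. Introduction

Graphs have $n$ vertices and $m$ edges, and may have parallel edges. In the *crossing spanning tree* problem we seek a cheapest spanning tree $T$ with $A\mathbf 1_T\le b$, where $A\in[0,1]^{k\times m}$ and $b\ge 1$. Let $\Delta\ge1$ bound the column sums of $A$, and let $N=m+k+\mathrm{nnz}(A)$. Quotas on disjoint colour classes give $\Delta=1$, a matroid intersection problem. Degree bounds give $\Delta=2$.

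### Previous results

**Matroid intersection.** The best known running time is $\tilde O(m\sqrt n)$, both for colourful spanning trees (Gabow and Stallmann [GS85]) and for the intersection of two graphic matroids (Gabow and Xu [GX89]). Blikstad, Mukhopadhyay, Nanongkai and Tu [BMNT23] match these bounds. They note the decades without progress, and that it is unclear whether these problems reduce to maximum flow. For the $k$-forest problem with small $k$, such a reduction is due to Arkhipov and Kolmogorov [AK24].

**Degree bounds with costs.** Goemans [Goe06] obtained cost $\mathrm{OPT}$ with degrees $b_v+2$, and Singh and Lau [SL15] improved this to $b_v+1$. For 0/1 matrices, violation $\Delta-1$ is possible [BKN10, KLS12]. These algorithms need extreme points of LPs and take large polynomial time.

Chekuri, Quanrud and Torres [CQT21] obtained cost $(1+\epsilon)\mathrm{OPT}$ in near-linear time, with loads at most
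$$\min\{O(\log k/\log\log k)\,b_i,\ (1+\epsilon)b_i+O(\epsilon^{-2}\log k)\}.$$
They posed the problem of finding fast algorithms with guarantees comparable to those of iterated rounding.

**Degree bounds without costs.** Let $B^*$ be the least maximum degree of a spanning tree. Fürer and Raghavachari [FR94] reach $B^*+1$ in time $\tilde O(mn)$. Following [DHZ20, CQT21, BFW26], the best bounds are those of Bhattacharya, Farokhnejad, Saranurak and Wang [BFSW26]: degree $B^*+1$ in time $\tilde O(mn^{2/3})$, and degree $\lceil(1+\epsilon)B^*\rceil+1$ in time $\tilde O(m/\epsilon^2)$. To our knowledge, even $B^*+\mathrm{polylog}(n)$ was not known in almost-linear time for general $B^*$.

### New results

**Theorem 1.** Given two graphs on a common set of $m$ edges, a largest edge set that is a forest in both can be found deterministically in time $m^{1+o(1)}$. The algorithm uses $O(\log^3 m)$ maximum flows in unit-capacity networks with $O(m\log^2 m)$ arcs, and $\tilde O(m)$ further time.

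Bipartite matching is a special case, so any improvement would also improve matching.

In the next two theorems, costs lie in $\{0,\dots,C\}$ and $\epsilon\in(0,1)$. We assume that some spanning tree satisfies the constraints, and $\mathrm{OPT}$ is the least cost of such a tree. Both algorithms are randomized and succeed with high probability.

**Theorem 2.** Given integer degree bounds $b_v$, one can find a spanning tree $T$ with
$$c(T)\le(1+\epsilon)\mathrm{OPT}\qquad\text{and}\qquad \deg_T(v)\le b_v+2\ \text{ for all }v$$
in time $m^{1+o(1)}\,\mathrm{poly}(1/\epsilon,\log C)$. In particular, binary search gives maximum degree at most $B^*+2$ in time $m^{1+o(1)}$.

**Theorem 3.** For the crossing spanning tree problem, one can find a spanning tree $T$ with
$$c(T)\le(1+\epsilon)\mathrm{OPT}\qquad\text{and}\qquad (A\mathbf 1_T)_i\le(1+\epsilon)b_i+\Delta\ \text{ for all }i$$
in time $N\cdot\mathrm{poly}(\Delta,1/\epsilon,\log(NC))$.

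Theorems 2 and 3 answer the question of [CQT21] for bounded-degree trees and for column-sparse constraints. We do not reach the exact Singh–Lau guarantee $(\mathrm{OPT},b_v+1)$. The polylogarithmic factors in these two theorems are large.

### Method

Section 2 gives the flow model. One flow computation moves a tree a $1/K$ fraction of the way to an optimum, where $K=O(\log^2 n)$. The result is an average of $K$ trees. Section 3 shows how to merge these into one tree without losing the progress. Section 4 deduces Theorem 1, and Section 5 uses the same tools to solve the degree LP to small *additive* error. Section 6 gives the fast form of iterated relaxation.

### Notation and cited tools

We identify edge sets with their incidence vectors. We write $w(T)=w\cdot T$, and $\deg_x(v)$ for the sum of $x_e$ over the edges at $v$. Logarithms written $\log$ are in base 2. We use the following results.

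* **Flows** [CKL+22, BCK+23]. An integral minimum-cost flow in a network with $m$ arcs, whose integer data have absolute value at most $U$, can be found deterministically in time $m^{1+o(1)}\mathrm{polylog}\,U$.
* **Dynamic trees** [ST83]. Links, cuts, connectivity tests, finding a marked edge on a path, and finding the $i$-th vertex of a path take $O(\log n)$ amortized time.
* **Contraction principle** [SB14, Lemma 26.9]. For a bounded set $\mathcal D\subseteq\mathbb R^q$ and independent uniform signs $\xi_i$, we have $\mathbb E\sup_{d\in \mathcal D}\sum_i\xi_i|d_i|\le\mathbb E\sup_{d\in \mathcal D}\sum_i\xi_id_i$.

Two results of [CQT21], needed only for Theorem 3, are stated in Section 5.2.

## 2. A flow model for the spanning tree polytope

Let $T$ be a rooted spanning tree of a connected loopless graph $(V,E)$. Every tree edge has an upper and a lower end. For $e\notin T$, let $T[e]$ be the tree path between the ends of $e$.

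A *block* $B$ consists of a set $\mathrm{Out}(B)\subseteq T$, a set $\mathrm{In}(B)\subseteq E\setminus T$, and a choice of *head* and *tail* for each edge of $\mathrm{In}(B)$. An edge may be oriented differently in different blocks.

A *selection* from a family of blocks chooses at most one pair $(e,f)\in \mathrm{In}(B)\times\mathrm{Out}(B)$ from each block $B$. Its *vector* is the sum of $\mathbf 1_e-\mathbf 1_f$ over the chosen pairs.

**Lemma 4 (flow model).** In time $\tilde O(m)$ one can construct a family of blocks, partitioned into $K=O(\log^2n)$ classes, with the following properties.

* **(a)** Within a class, the Out-sets are disjoint, the In-sets are disjoint, and each vertex is a head in at most one block.
* **(b)** If $d$ is the vector of a selection from a single class, then $T+d$ is a spanning tree.
* **(c)** For every spanning tree $T'$, the difference $T'-T$ is the vector of a selection from the whole family.

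*Proof.* Call the edge from a vertex to a child with largest subtree *heavy*, breaking ties so that each non-leaf has one such edge. Each non-heavy edge, and the heavy edge at the root, starts a *chain* that continues downward along heavy edges. The chains partition $T$.

The path from the root to a vertex $u$ meets at most $1+\log n$ chains, each in a prefix. Let $p_Q(u)\ge0$ be the length of this prefix in chain $Q$. The *depth* of $Q$ is the number of chains met by the root path of its top vertex. A root path meets at most one chain of each depth, so $T[e]$ meets at most two. Fix any linear order of the chains.

Number the edges of each chain $1,2,\dots$ from the top. If $e=uv\notin T$ and $T[e]$ meets $Q$, the intersection is the interval $(p,p']$, where $\{p,p'\}=\{p_Q(u),p_Q(v)\}$ and $p<p'$. Partition it into its maximal dyadic intervals $I=(j2^\ell,(j+1)2^\ell]$, and call these the *pieces* of $e$. Maximality gives
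$$
\begin{aligned}
(j+1)2^\ell\le p'<(j+2)2^\ell &\qquad\text{if $j$ is even},\\
(j-1)2^\ell<p\le j2^\ell &\qquad\text{if $j$ is odd}.
\end{aligned}\tag{1}
$$
The head of $e$ for this piece is the end attaining $p'$ if $j$ is even, and the end attaining $p$ if $j$ is odd. In both cases the root path of the head meets $Q$. The *flag* of the piece is 1 if $T[e]$ meets a later chain of the same depth as $Q$, and is 0 otherwise.

For each triple $(Q,I,\text{flag})$ that occurs, create a block with Out-set $I$. Its In-set consists of the edges that have this piece with this flag. Its class is
$$(\text{depth of }Q,\ \ \ell,\ \ j\bmod 2,\ \ \text{flag}).$$
There are $O(\log^2n)$ classes, and the construction takes $\tilde O(m)$ time.

*(a)* Fix a class. Its Out-sets are clearly disjoint. For a given edge $e$, the depth and flag determine $Q$, because two chains of equal depth met by $T[e]$ get different flags. Then (1) determines $j$. A head $u$ likewise determines $Q$, as the chain of the given depth on its root path, and then determines $j$ by (1).

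*(b)* Order the blocks of the class as follows. Take the chains in increasing order if the flag is 0, and in decreasing order if it is 1. Within a chain, go downward if $j$ is even and upward if $j$ is odd.

For $e\in\mathrm{In}(B)$, the path $T[e]$ contains $\mathrm{Out}(B)$ and avoids the Out-set of every later block. For blocks on other chains this follows from the flag, since $T[e]$ meets at most two chains of this depth. For blocks on the same chain it follows from (1).

Now perform the selected exchanges from the last block to the first. When the pair $(e,f)$ is reached, the path $T[e]$ is still intact and contains $f$. So each exchange produces a spanning tree.

*(c)* Orient tree edges downward and other edges arbitrarily. Let $\partial e\in\mathbb R^V$ be the signed incidence vector of $e$. For $e\notin T$ we have $\partial e=\sum_{f\in T}M_{ef}\,\partial f$, where $M_{ef}=\pm1$ on $T[e]$ and $M_{ef}=0$ elsewhere. The sign is constant on each piece of $e$, and the pieces partition $T[e]$. Hence $M=XY$, where $X_{eB}\ne0$ exactly when $e\in\mathrm{In}(B)$, and $Y_{Bf}\neq0$ exactly when $f\in\mathrm{Out}(B)$.

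Since $T'$ is a spanning tree, the square submatrix $M[T'\setminus T,\ T\setminus T']$ is nonsingular. By the Cauchy–Binet formula, there is a set $\mathcal B$ of blocks such that both $X[T'\setminus T,\mathcal B]$ and $Y[\mathcal B,T\setminus T']$ are nonsingular. A nonzero term in each determinant gives bijections from $\mathcal B$ to $T'\setminus T$ and to $T\setminus T'$. These form the required selection. ∎

By adding empty classes we take $K$ to be a power of two. Splitting a selection by classes and applying (b) gives:

> **(★)** If $d$ is the vector of any selection, then $T+d/K$ is the average of $K$ spanning trees, which can be listed in time $\tilde O(m)$.

## 3. Merging trees along trails

A *couple* is a pair $(S,S')$ of spanning trees of one graph, together with a *type* $\pm1$. Its *occurrences* are the edges of $S\triangle S'$. Occurrences in different couples count as different objects.

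To *resolve* a couple is to choose a spanning tree $S''$ with $S\cap S'\subseteq S''\subseteq S\cup S'$. The *sign* $\chi(o)$ of an occurrence equals the type if $o\in S''$, and minus the type otherwise. Thus
$$2S''=S+S'+\text{type}\cdot\sum_o\chi(o)\mathbf 1_o.\tag{2}$$

The next lemma combines base merging, as in swap rounding [CVZ10], with the Euler partition idea of [Gab76].

**Lemma 5 (trails).** Suppose we are given a collection of couples, a partial matching on the set of all their occurrences, and a real weight $\hat w(o)$ for each unmatched occurrence. In near-linear time we can resolve all couples so that matched occurrences have opposite signs and
$$\sum_{o\text{ unmatched}}\hat w(o)\chi(o)\le0.$$

*Proof.* We modify the trees so that the current symmetric differences consist of the occurrences not yet signed. Let $e\in S\setminus S'$; the other case is symmetric.

* To *keep* $e$, find an edge $f\notin S$ on $S'[e]$, and replace $S'$ by $S'+e-f$.
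* To *discard* $e$, find an edge $f$ on $S'[e]$ that joins the two components of $S-e$, and replace $S$ by $S-e+f$.

In both cases $f$ exists and lies in $S'\setminus S$. Afterwards one of $e,f$ is in both trees and the other is in neither. With dynamic trees, the first case is a path query and the second is a binary search along $S'[e]$.

So in $O(\log^2n)$ amortized time we can perform the following *step*: give sign $-$ to an unsigned occurrence of our choice, whereupon one other unsigned occurrence, not of our choice, receives sign $+$.

A *trail* begins with a step at some occurrence. Whenever $+$ lands on a matched occurrence whose mate is unsigned, the trail continues with a step at that mate. Otherwise it ends. We maintain that, between trails, mates are either both unsigned or oppositely signed.

While some unmatched occurrence is unsigned, begin a trail at the heaviest one. This trail can end only by giving $+$ to another unmatched occurrence, whose weight is no larger. Its contribution to the weighted sum is therefore at most 0.

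After that, begin trails at arbitrary unsigned occurrences. Such a trail can end only by giving $+$ to the mate of its first occurrence. Both kinds of trail preserve the invariant. When all occurrences are signed, the two trees of each couple coincide. ∎

## 4. Proof of Theorem 1

Let $G_1,G_2$ have the common edge set $E$. Delete the edges that are loops in either graph. Make each graph connected by identifying one vertex from each component, which does not change its forests. The task is now to maximize $|T_1\cap T_2|$ over spanning trees $T_i$ of $G_i$.

Let $(T_1^*,T_2^*)$ be optimal. Let $(T_1,T_2)$ be the current pair, with deficit $g=|T_1^*\cap T_2^*|-|T_1\cap T_2|$. We show how to reduce the deficit to at most $(1-1/K)g$.

**Flow step.** Apply Lemma 4 to both trees, with the same $K$. Build a unit-capacity network with a node for each element of $E$, a source and a sink, as follows.

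* For each block $B$, add an arc $B^-\to B^+$ between two new nodes.
* For a block of $T_1$, add arcs from $\mathrm{Out}(B)$ to $B^-$ and from $B^+$ to $\mathrm{In}(B)$.
* For a block of $T_2$, add arcs from $\mathrm{In}(B)$ to $B^-$ and from $B^+$ to $\mathrm{Out}(B)$.
* Add arcs from the source to $T_1\setminus T_2$, and from $T_2\setminus T_1$ to the sink.

Integral flows through the blocks correspond to pairs of selections. If their vectors are $d_1,d_2$, the net flow from element $e$ into the blocks is $(d_2-d_1)_e$.

We claim that the maximum flow value $\varphi$ is at least $g$. By Lemma 4(c) there are selections with $d_i=T_i^*-T_i$. For these,
$$d_2-d_1=(T_1-T_2)-(T_1^*-T_2^*).$$
So they route unit supplies at $T_1\setminus T_2$ and at $T_2^*\setminus T_1^*$ to unit demands at $T_2\setminus T_1$ and at $T_1^*\setminus T_2^*$. Decompose this routing into cycles and (possibly trivial) paths. At least $|T_1\setminus T_2|-|T_1^*\setminus T_2^*|=g$ of the paths join a supply of the first kind to a demand of the first kind. This proves the claim.

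Compute an integral maximum flow, with selection vectors $d_1,d_2$. By (★), $a_i=KT_i+d_i$ is a sum of $K$ spanning trees of $G_i$. Flow conservation at the elements gives
$$\|a_1-a_2\|_1=K|T_1\triangle T_2|-2\varphi.\tag{3}$$

**Halving step.** Suppose each $a_i$ is given as a sum of $q$ spanning trees of $G_i$, with $q$ even. Group the trees of $G_1$ into couples of type $+1$, and those of $G_2$ into couples of type $-1$.

The number of occurrences of an element $e$ has the parity of $(a_1-a_2)_e$. Match these occurrences with each other, leaving one unmatched if their number is odd. Give that one the weight $\operatorname{sgn}(a_1-a_2)_e$.

Apply Lemma 5, and let $a_i'$ be the sum of the $q/2$ resulting trees of $G_i$. By (2), $2(a_1'-a_2')_e$ equals $(a_1-a_2)_e$ plus the sign of the unmatched occurrence of $e$, if there is one. When there is one, $(a_1-a_2)_e$ is a nonzero integer. Hence
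$$2\|a_1'-a_2'\|_1=\|a_1-a_2\|_1+\sum_{o\text{ unmatched}}\hat w(o)\chi(o)\le\|a_1-a_2\|_1 .$$

After $\log K$ halvings we have single trees $T_1',T_2'$. By (3), $|T_1'\triangle T_2'|\le|T_1\triangle T_2|-2g/K$. So the deficit is now at most $(1-1/K)g$. It is an integer, so it vanishes after $O(K\log m)$ repetitions. ∎

**Remark.** The proof also applies when the second matroid is a partition matroid with arbitrary quotas. Use one block per part, with an uncapacitated middle arc, and put all these blocks in one class. Exchanges are made within a part. Thus feasibility of crossing constraints on disjoint edge sets, such as degree bounds on an independent set, is decided exactly in time $m^{1+o(1)}$.

## 5. Sparse LP solvers

Fix $A$, $b$, and a *scale* vector $s\ge1$ indexed by the rows of $A$. For $F\subseteq H\subseteq E$, call a spanning tree $T$ *admissible* if $F\subseteq T\subseteq H$. Let $P(H,F)$ be the convex hull of the admissible trees. For a set $W$ of rows, put
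$$\mathcal Q(t)=\{x\in P(H,F):\ A_ix\le b_i+ts_i\ \text{ for all } i\in W\}.$$

A *sparse solver* receives $H,F,W$, a number $t\in[0,1]$ with $\mathcal Q(t)\ne\emptyset$, costs $w\ge1$, and an accuracy $\eta\in(0,1/2]$. It returns a list of admissible trees whose average $x$ satisfies
$$x\in\mathcal Q(t+\eta)\quad\text{and}\quad w\cdot x\le(1+\eta)L,\qquad\text{where } L=\min_{x'\in\mathcal Q(t)}w\cdot x'.$$
The list must have length $\mathrm{poly}(1/\eta,\Lambda)$, where $\Lambda=\log(N\|w\|_\infty/\eta)$. In this section $\tilde O$ hides factors polynomial in $\Lambda$.

### 5.1 Additive accuracy for degree constraints

**Proposition 6.** For degree constraints with $s=\mathbf 1$, there is a deterministic sparse solver that runs in time $m^{1+o(1)}\mathrm{poly}(1/\eta,\Lambda)$.

We work in the graph $H$. Put $\beta_v=\min\{n,b_v+t\}$ for $v\in W$, and $\beta_v=n$ otherwise. Below, $y$ is a vector of vertex prices with $0\le y_v\le2^{O(\Lambda)}$, and $Y=\sum_vy_v$.

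An edge lies in two degree constraints, while a flow can track only one. We use flows for one end of each edge and prices for the other. The priced ends will contribute only a polylogarithmic load at each vertex.

**Lemma 7 (merging).** Let $x=(S+S')/2$ for admissible trees $S,S'$. Let $\kappa\in[1/2,1]$ and $\delta\in(0,1)$. In time $\tilde O(n/\delta)$ we can find an admissible tree $S''$ such that $u=\deg_{S''}-\deg_x$ satisfies
$$\|u\|_\infty=O(\Lambda/\delta),\qquad(1-\delta)\kappa\, w(S'')+y\cdot u\le\kappa\, w\cdot x+\delta Y.$$

*Proof.* Root both trees and view them as a couple of type $+1$. Each occurrence $e$ has an upper and a lower end in the tree containing it. Give it the key $a(e)=\kappa w_e+y_{\mathrm{lower}(e)}$. The values $\lfloor\log_{1+\delta}a(e)\rfloor$ divide the occurrences into $O(\Lambda/\delta)$ buckets.

Match occurrences that have the same upper end and the same bucket, leaving at most one unmatched in each such group. Apply Lemma 5 with $\hat w(e)=a(e)+y_{\mathrm{upper}(e)}$.

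A vertex is the lower end of at most two occurrences. It is the upper end of $O(\Lambda/\delta)$ unmatched ones, and matched pairs cancel at their upper end. This bounds $\|u\|_\infty$.

By (2),
$$\kappa w(S'')-\kappa w\cdot x+y\cdot u=\tfrac12\sum_e\chi(e)\hat w(e).$$
The unmatched occurrences contribute at most 0 to the sum. A matched pair with kept edge $e^+$ and discarded edge $e^-$ contributes $a(e^+)-a(e^-)\le\delta a(e^+)$. The keys of the kept occurrences sum to at most $\kappa w(S'')+2Y$. The inequality follows. ∎

**Lemma 8 (oracle).** Given $y$, we can use $\tilde O(1)$ minimum-cost flows on $\tilde O(m)$ arcs, and $\tilde O(m/\eta)$ further time, to find an admissible tree $T$ and a vector $r\in\mathbb R^V$ with
$$\deg_T\le\beta+r,\qquad\|r\|_\infty\le\rho=\tilde O(1/\eta),\qquad(1-\eta)w(T)+y\cdot r\le L+\eta+\eta Y.$$

*Proof.* We maintain an average $x$ of admissible trees, a vector $r$ with $\deg_x\le\beta+r$, and a discount $\kappa\le1$. The potential is $\Phi=\kappa w\cdot x+y\cdot r$.

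Initially $x$ is a cheapest admissible tree, $r=\deg_x-\beta$, and $\kappa=1$. So $\|r\|_\infty\le n$ and $\Phi\le L+nY$. Let $\delta=\eta/\mathrm{poly}(\Lambda)$ be sufficiently small. Each phase starts with a single tree $x=T$ and has two steps.

*Flow step.* Apply Lemma 4 to $T$, and put $\tau=\beta-\deg_T$. For a selection with vector $d$, count its pairs $(e,f)$ to define
$$
\begin{aligned}
\mu_v&=\#\{e\text{ with tail }v\}-\#\{f\text{ with upper end }v\},\\
\sigma_v&=\#\{e\text{ with head }v\}-\#\{f\text{ with lower end }v\}.
\end{aligned}
$$
Then $\deg_d=\mu+\sigma$. By Lemma 4(a), $\|\sigma\|_\infty\le K$. We optimize over selections that remove no edge of $F$, and over integer vectors $h$:
$$\min\ \kappa w\cdot d+y\cdot(\sigma+h)\quad\text{subject to}\quad\mu\le h,\quad\lfloor\tau\rfloor-K\le h\le\lceil\tau\rceil+K.\tag{4}$$

This is a minimum-cost circulation problem. Take the nodes $V$, a hub node, and the following arcs.

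* For each block $B$, an arc $B^-\to B^+$ of capacity 1 and cost 0.
* For $e\in\mathrm{In}(B)$, an arc $\mathrm{tail}(e)\to B^-$ of cost $\kappa w_e+y_{\mathrm{head}(e)}$.
* For $f\in\mathrm{Out}(B)\setminus F$, an arc $B^+\to\mathrm{upper}(f)$ of cost $-\kappa w_f-y_{\mathrm{lower}(f)}$.
* For each $v$, an arc from the hub to $v$ of cost $y_v$. Its flow $h_v$, possibly negative, has the bounds in (4).
* For each $v$, a free arc from $v$ to the hub, which carries $h_v-\mu_v\ge0$.

After rounding costs to $O(\Lambda)$ bits, one flow computation gives an integral solution within $\delta$ of the fractional optimum.

To bound that optimum, write a minimizer $x^*$ of $w$ over $\mathcal Q(t)$ as a convex combination of admissible trees. Average the selections that Lemma 4(c) gives for these trees, and call the resulting quantities $\mu^*,\sigma^*$. Then $\mu^*+\sigma^*=\deg_{x^*}-\deg_T\le\tau$. So $h^*=\tau-\sigma^*$ gives a fractional circulation of cost $\kappa(L-w(T))+y\cdot\tau$. The computed solution therefore satisfies
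$$\kappa w\cdot d+y\cdot(\sigma+h-\tau)\le L-\kappa w(T)+\delta.\tag{5}$$

Now set
$$x\leftarrow T+d/K,\qquad r\leftarrow(1-1/K)\,r+(\sigma+h-\tau)/K.$$
The invariant $\deg_x\le\beta+r$ persists, because
$$\deg_x\le\deg_T+(h+\sigma)/K=(1-1/K)\deg_T+\beta/K+(\sigma+h-\tau)/K.$$
By (5), the new potential is at most $(1-1/K)\Phi+L/K+\delta$. Also $\|\sigma+h-\tau\|_\infty\le3K$.

*Merge step.* By (★), $x$ is an average of $K$ admissible trees. Merge them in pairs by Lemma 7, in $\log K$ levels. After each level, add the change in $\deg_x$ to $r$, and multiply $\kappa$ by $1-\delta$. A level preserves the invariant, raises $\Phi$ by at most $\delta Y$, and raises $\|r\|_\infty$ by $O(\Lambda/\delta)$.

Over a whole phase, then,
$$
\begin{aligned}
\Phi_{\rm new}-L&\le(1-1/K)(\Phi-L)+\delta(1+Y\log K),\\
\|r_{\rm new}\|_\infty&\le(1-1/K)\|r\|_\infty+\tilde O(1/\delta).
\end{aligned}
$$
After $j=\lceil K\ln(n/\delta)\rceil$ phases we have
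$$\Phi\le L+\delta Y+K\delta(1+Y\log K),\qquad\|r\|_\infty=\tilde O(1/\delta),\qquad\kappa\ge1-\delta j\log K.$$
For our choice of $\delta$, this gives $\Phi\le L+\eta+\eta Y$, and $\kappa\ge1-\eta\ge1/2$ throughout. ∎

*Proof of Proposition 6.* We use multiplicative weights without normalization. Assume $\rho\ge1$. Let $\lambda=\eta/\rho^2$ and $R=\lceil C_0\Lambda/(\lambda\eta)\rceil$ for a large constant $C_0$.

Start with $y^1_v=\eta/n$. For $j=1,\dots,R$, obtain $(T^j,r^j)$ from Lemma 8 with prices $y^j$, and set
$$y_v^{j+1}=y_v^j\exp\big(\lambda(r^j_v-2\eta)\big).$$
The prices passed to the oracle can be rounded to $O(\Lambda)$ bits. Running the oracle with a slightly smaller $\eta$ absorbs the error.

Since $|\lambda r^j_v|\le1$, we have $e^{\lambda r^j_v}\le1+\lambda r^j_v+\lambda\eta$. With $\lambda'=\lambda e^{-2\lambda\eta}\in[\lambda/2,\lambda]$, Lemma 8 gives
$$Y^{j+1}\le Y^j+\lambda'\big(L+\eta-(1-\eta)w(T^j)\big).\tag{6}$$
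In particular $Y^j\le\eta+\lambda R(L+1)=2^{O(\Lambda)}$ throughout, as the oracle requires.

Let $x$ be the average of the trees $T^j$. Sum (6) over $j$, and use $Y^1=\eta$, $Y^{R+1}\ge0$ and $\lambda'R\ge1$. This gives $(1-\eta)\,w\cdot x\le L+2\eta$. Next, $y_v^{R+1}\le Y^{R+1}$ gives
$$\deg_x(v)-\beta_v\le\frac1R\sum_jr_v^j\le2\eta+\frac{\ln(nY^{R+1}/\eta)}{\lambda R}\le3\eta.$$
Since $L\ge1$, dividing $\eta$ by a constant completes the proof. The list has $R=\tilde O(\eta^{-4})$ trees. ∎

### 5.2 Multiplicative accuracy for general constraints

We use two results of [CQT21], each with a parameter $\alpha\in(0,1/2)$.

* **Theorem 1.1 there.** For a feasible crossing spanning tree LP, one can find a point $z$ of the spanning tree polytope whose cost and constraints are within a factor $1+\alpha$. This takes time $\tilde O(N/\alpha^2)$ and succeeds with high probability.
* **Theorem 1.7 there.** Given such a point $z$, one can sample in time $\tilde O(m/\alpha^2)$ a spanning tree whose edges are negatively correlated and have marginals at most $(1+\alpha)z$.

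**Proposition 9.** For any $A\in[0,1]^{k\times m}$ and $s=b\ge1$, there is a randomized sparse solver that runs in time $N\,\mathrm{poly}(1/\eta,\Lambda)$ and succeeds with high probability.

*Proof.* Contract $F$ in $H$, delete loops, and reattach the edges of $F$ as a pendant path. The spanning trees of this graph are exactly the admissible trees. Put $\alpha=\eta/8$, compute $z$ for the rows $W$ with bounds $(1+t)b$, and sample $O(\alpha^{-2}\log N)$ trees independently.

Chernoff bounds hold under negative correlation [PS97]. As $b\ge1$, with high probability the average $x$ satisfies
$$A_ix\le(1+\alpha)^3(1+t)b_i\le(1+t+\eta)b_i\qquad\text{for all }i\in W.$$
By Markov's inequality, $w\cdot x\le(1+\alpha)^3L\le(1+\eta)L$ with probability at least $\alpha/2$. Repeat the sampling $O(\alpha^{-1}\log N)$ times and return the cheapest list. ∎

## 6. Iterated relaxation from approximate solutions

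**Proposition 10.** Let $c\ge1$. Suppose the LP $\min\{c\cdot x:x\in P(E,\emptyset),\ Ax\le b\}$ is feasible, with value $L_0$. With high probability we can find a spanning tree $T$ with
$$c(T)\le(1+\epsilon)L_0,\qquad A_iT\le b_i+\epsilon s_i+\Delta\quad\text{for all }i.$$
The algorithm makes at most $q$ calls to a sparse solver, each with accuracy parameter at least $1/q$, and uses $Nq$ further time. Here $q=\mathrm{poly}(\Delta,1/\epsilon,\log(N\|c\|_\infty))$.

The counting argument of [BKN10, KLS12], with slack as in [Ban19], shows that *extreme* points have many zero coordinates. We cannot afford to compute extreme points. Instead we use random linear objectives, in the spirit of Eldan and Singh [ES18], to reach a point with many very small coordinates. The solver's short list of trees then turns many of these into exact zeros.

If the solver is randomized, we analyze an error-free solver and add its failure probability by a union bound.

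### 6.1 Rounds

Set
$$\gamma=\frac{\epsilon}{2\Delta+\epsilon},\qquad\ell=\Big\lceil\frac8\gamma\ln(2m)\Big\rceil,\qquad\eta=\frac\epsilon{8(\ell+1)}.$$
Choose $R=\mathrm{poly}(1/\eta,\log(N\|c\|_\infty))$ to bound the length of every list returned at accuracy $\eta$ for costs at most $5Rn\|c\|_\infty$. This is possible because that length depends only polylogarithmically on the costs. Put
$$\theta=\frac{\eta}{4R},\qquad\omega=\frac{\theta\gamma^2}{32R^2}.$$

First call the solver on the original LP at accuracy $\eta$, and set $t=\eta$. Each round starts from a list of at most $R$ trees, with average $x^0$. Let $H$ be their union and $F$ their intersection. Define
$$J=H\setminus F,\qquad M=|J|,\qquad Z=|H|-(n-1),\qquad U=c\cdot x^0,$$
$$W=\{i:\ A_iH>b_i+\epsilon s_i+\Delta\}.$$
We maintain $x^0\in\mathcal Q(t)$ and $t\le\epsilon/2$. The sets $H$ and $W$ only shrink from round to round.

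If $Z=0$, then $x^0=H$ is a tree. Since $H\in\mathcal Q(t)$, the set $W$ is empty. So $H$ satisfies the required bounds, and we output it.

Suppose $Z\ge1$. Each listed tree omits exactly $Z$ edges of $H$, so
$$Z\le M\le RZ.\tag{7}$$
The nonnegative vector $H-x^0$ has coordinate sum $Z$, and $A_i(H-x^0)>\Delta+\epsilon/2$ for $i\in W$. Summing over $W$ gives
$$|W|\le\frac{\Delta Z}{\Delta+\epsilon/2}=(1-\gamma)Z.\tag{8}$$

We will show that one round decreases $Z$ by at least $\gamma Z/8$, increases $t$ by at most $2\eta$, and multiplies the cost by at most $1+4\eta$. Then there are at most $\ell$ rounds, and $t\le(2\ell+1)\eta\le\epsilon/2$ throughout. The final cost is at most $(1+4\eta)^{\ell+1}L_0\le(1+\epsilon)L_0$, as required.

### 6.2 A point with few small coordinates has room to move

Let $D(x)=\{e\in J:x_e\le\theta\}$. Call $x$ *ripe* if $|D(x)|\ge\gamma Z/4$.

Let $\xi$ be a random vector supported on $J$ with independent coordinates. Each coordinate equals $+1$ and $-1$ with probability $p=\gamma Z/(4M)$ each, and is 0 otherwise.

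**Lemma 11.** Let $x\in\mathcal Q(t)$ not be ripe. For any vector $g$, let $\mathcal Q'=\{x'\in\mathcal Q(t):g\cdot x'\le g\cdot x\}$. Then
$$\mathbb E\max_{x'\in\mathcal Q'}\xi\cdot(x'-x)\ge\omega M.$$

*Proof.* We first note that a face of the spanning tree polytope whose trees have union $H'$ has dimension at least $|H'|-(n-1)$. Indeed, the trees of the face are the minimum spanning trees for some weight function. Fix one of them, $T$. Each $e\in H'\setminus T$ lies in some minimum spanning tree, so it has the same weight as some $f\in T[e]$. Hence $T+e-f$ is in the face. These $|H'\setminus T|$ directions are linearly independent.

Let $I=\{e:\xi_e=-1\}$. By Markov's inequality, $|I|\le\gamma Z/2$ with probability at least $1/2$. For such an $I$, let $x^I$ be a vertex minimizing $g$ over the polytope
$$\{x'\in\mathcal Q(t):x'_e=x_e\text{ for all }e\in I\}.$$
This polytope contains $x$, so $x^I\in\mathcal Q'$. Because $x^I$ is a vertex, the smallest face of $P(H,F)$ containing it has dimension at most $|W|+|I|$. By (8) this is at most $(1-\gamma/2)Z$.

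By the first paragraph, $x^I$ therefore vanishes on at least $\gamma Z/2$ edges of $H$, all of them in $J$. Since $x$ is not ripe, at least $\gamma Z/4$ of these edges have $x_e>\theta$. Thus $\|x^I-x\|_1\ge\theta\gamma Z/4$.

Given $I$, the vector $x^I-x$ is fixed and is supported on $J\setminus I$. Each coordinate of $\xi$ in $J\setminus I$ has conditional mean $p/(1-p)\ge p$. The maximum below is always nonnegative, since $x\in\mathcal Q'$. Using (7), we get
$$\mathbb E\max_{x'\in\mathcal Q'}\sum_e\xi_e|x'_e-x_e|\ \ge\ \frac12\cdot p\cdot\frac{\theta\gamma Z}4\ =\ \frac{\theta\gamma^2Z^2}{32M}\ \ge\ \omega M.$$
Given its support, $\xi$ consists of independent uniform signs. The contraction principle now removes the absolute values. ∎

### 6.3 Finding a ripe point

Let $\lambda=\eta U/M$ and
$$\Psi(x)=c\cdot x+\lambda\sum_{e\in J}x_e(1-x_e).$$
Then $\Psi(x)\ge c\cdot x\ge0$ on $P(H,F)$, and $\Psi(x^0)\le(1+\eta)U$.

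Let $S_0=\lceil8/(\eta\omega^2)\rceil$. Let $S=S_0\lceil C_1\log(N\ell)\rceil$ for a large constant $C_1$, and let $\eta'=\eta/S$. Note that $\eta'\le\eta\omega^2/8$.

Start with $x=x^0$. Repeat the following until $x$ is ripe, at most $S$ times.

1. Draw $\xi$. Put $g=\nabla\Psi(x)$ and $w=g-\lambda\omega\xi+2\lambda\mathbf 1_J$.
2. Call the solver on $\mathcal Q(t)$ with costs $w$ and accuracy $\eta'$. Let $x^+$ be the resulting average, and increase $t$ by $\eta'$.
3. If $\Psi(x^+)\le\Psi(x)$, replace $x$ by $x^+$.

In total, $t$ grows by at most $\eta$. We have $c\le w\le c+4\lambda\mathbf 1_J$. Hence $w\ge1$, and $w\cdot x\le(1+5\eta)U\le2U$.

Consider one iteration. Let $d=x^+-x$, and let $X$ be the maximum in Lemma 11. The function $\mathbf 1_J\cdot x'$ is constant on $P(H,F)$. So the point attaining $X$ has $w$-cost at most $w\cdot x-\lambda\omega X$. The solver's guarantee then gives
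$$w\cdot d\le-\lambda\omega X+2\eta'U.$$
Since $d$ is supported on $J$ and its coordinates sum to zero,
$$\Psi(x^+)-\Psi(x)=g\cdot d-\lambda\|d\|_2^2=w\cdot d+\lambda\big(\omega\,\xi\cdot d-\|d\|_2^2\big)\le w\cdot d+\frac{\lambda\omega^2M}4.$$
By Lemma 11 and $\lambda M=\eta U$, the expected decrease of $\Psi$ is at least
$$\tfrac34\eta\omega^2U-2\eta'U\ge\tfrac12\eta\omega^2U.$$

Consider a batch of $S_0$ iterations, from any starting state. Suppose it ends without a ripe point with probability $\pi$. Then each of its iterations is executed with probability at least $\pi$. So the expected total decrease is at least $\pi S_0\eta\omega^2U/2\ge4\pi U$. The decrease is never more than $2U$, so $\pi\le1/2$.

Hence, with high probability, we reach a ripe point $x\in\mathcal Q(t)$ within $S$ iterations. It satisfies $c\cdot x\le\Psi(x^0)\le(1+\eta)U$.

### 6.4 Deleting edges

Let $D=D(x)$ for this ripe point. Call the solver at the coarser accuracy $\eta$, with costs
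$$w=c+\frac{4RU}{|D|}\mathbf 1_D,$$
and increase $t$ by $\eta$. These costs are at most $5Rn\|c\|_\infty$, so the returned list has at most $R$ trees.

We have $w\cdot x\le(1+\eta)U+4RU\theta=(1+2\eta)U$. So the average $x^1$ of the new list satisfies
$$c\cdot x^1\le w\cdot x^1\le(1+4\eta)U\le2U.$$
It follows that $\sum_{e\in D}x^1_e\le|D|/(2R)$. Every edge used by the list has $x^1_e\ge1/R$. Therefore at least $|D|/2\ge\gamma Z/8$ edges of $H$ are unused.

The next round starts from this list. This establishes the three claims about a round made in Section 6.1. All parameters have the stated polynomial size, so Proposition 10 is proved. ∎

## 7. Proofs of Theorems 2 and 3

Replace the costs $c$ by $1+\lceil n/\epsilon\rceil c$. A $(1+\epsilon)$-approximation for the new costs has original cost at most $(1+\epsilon)\mathrm{OPT}+\epsilon^2$. By integrality this cost is 0 if $\mathrm{OPT}=0$, and it is at most $(1+2\epsilon)\mathrm{OPT}$ otherwise. So, after halving $\epsilon$, we may assume $c\ge1$. Also $L_0\le\mathrm{OPT}$.

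For Theorem 2, apply Proposition 10 with $\Delta=2$, $s=\mathbf 1$, and the solver of Proposition 6. Each degree is an integer that is at most $b_v+2+\epsilon$, and hence at most $b_v+2$.

For Theorem 3, apply Proposition 10 with $s=b$ and the solver of Proposition 9. ∎
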